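\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem*{thrm}{Theorem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}

\newcommand{\lser}[1]{(\!(#1)\!)}
\newcommand{\pow}[1]{[\![#1]\!]}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ed}{\mathcal{E}^\dagger}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\hC}{\widehat{C}}
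\newcommand{\rig}{\mathrm{rig}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\TR}{\mathrm{TR}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Rlim}{\mathbf{R}\mathrm{lim}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spec}{Spec}

\title{Rigid cohomology of analytic spaces over Laurent series fields: Finiteness and overconvergence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $k$ be a perfect field of characteristic $p$. We extend rigid cohomology to all proper rigid analytic spaces over $k\lser{t}$, with no hypothesis of smoothness, algebraicity or reduction type. We prove that it is finite dimensional and that it descends, with its Frobenius and its Gauss--Manin connection, to the bounded Robba ring $\ed$. In particular it is quasi-unipotent. For algebraic varieties this is a theorem of Kedlaya and of Lazda and P\'al. The proof combines $h$-descent for rational derived de Rham--Witt cohomology with a general principle: for a $t$-adically complete complex, finite dimensionality over the Amice ring forces overconvergence.
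\end{abstract}

\tableofcontents

\section*{Introduction}\addcontentsline{toc}{section}{Introduction}

Tate expected $p$-adic Hodge theory to be a theory of proper analytic spaces, not only of algebraic varieties. Over a $p$-adic field this has been borne out. Scholze proved that the cohomology of a smooth proper rigid space is de Rham \cite{Sch}, hence potentially semistable, and the theory now covers singular spaces as well \cite{Guo,Bos}. The subject of this paper is the corresponding question in equal characteristic.

Let $k$ be a perfect field of characteristic $p$, and put $F=k\lser{t}$ and $S=W(k)\pow{t}$. Let $\cO$ be the $p$-adic completion of $S[1/t]$, so that $\cE=\cO[1/p]$ is the Amice ring. Let $\cO^\dagger\subset\cO$ be the subring of all sums
$$\sum_{r\geq 0}p^rt^{-m-Nr}s_r\qquad (m,N\geq 0,\ s_r\in S).$$
Then $\ed=\cO^\dagger[1/p]$ is the field of bounded elements of the Robba ring $\cR$. These rings carry the Frobenius $\sigma$ with $\sigma(t)=t^p$. The $p$-adic cohomology of a variety over $F$ is a $(\varphi,\nabla)$-module over $\cE$, whereas the monodromy theorem of Andr\'e, Kedlaya and Mebkhout \cite{And,Ked2,Meb} is about modules over $\cR$. One can pass from the first ring to the second if the module is \emph{overconvergent}, that is, defined over $\ed$. Lazda and P\'al \cite{LP1} therefore proposed overconvergence as the counterpart of potential semistability, and set out to prove it for everything that comes from geometry.

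For algebraic varieties this is now understood. Kedlaya treated the smooth proper case \cite{Ked1}, and Lazda and P\'al the general one \cite{LP2}. Caro and Liu have since developed categories of coefficients \cite{Car,Liu1,Liu2}, and Qin has revisited the subject using stacks \cite{Qin}. For rigid analytic spaces in characteristic $p$ there are cohomology theories with values on the Fargues--Fontaine curve \cite{LBV,ABLRS}, which play the role of modules over $\cR$. We have not found in the literature a theory over $\ed$, nor, for singular spaces, a finite dimensional theory over $\cE$. A proper rigid space need not admit any non-constant meromorphic function, so one cannot fibre it in curves, as one does in proving finiteness or constructing alterations for algebraic varieties.

By a \emph{proper pair} we mean a proper rigid space $X$ over $F$ together with a closed analytic subspace $Z$, which we omit from the notation when it is empty. Our main result is the following.

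\begin{thrm}[\ref{main}, \ref{algebraic}, \ref{monodromy}]
To every proper pair $(X,Z)$ one can functorially attach finite dimensional $(\varphi,\nabla)$-modules $H^i_\rig(X,Z/\ed)$ over $\ed$, with the following properties.
\begin{enumerate}
\item Their base change to $\cE$ is the rational crystalline cohomology of $(X,Z)$, computed on hypercovers by smooth affinoids.
\item They satisfy the long exact sequence of a pair and excision for projective modifications, and $H^i_\rig(X/\ed)=0$ for $i>2\dim X$.
\item If $(X,Z)$ is algebraic, their base change to $\cE$ is Berthelot's $H^i_{c,\rig}((X\setminus Z)/\cE)$.
\item Their base change to $\cR$ is quasi-unipotent.
\end{enumerate}
\end{thrm}

In \cite{LP1} base change from $\ed$ to $\cE$ is singled out as the fundamental problem, because it implies finite dimensionality. We show that the implication can be reversed, for reasons which have nothing to do with geometry. Call a complex $C$ of $S$-modules \emph{admissible} if it is $t$-adically complete modulo $p$ and satisfies mild conditions on torsion (Definition \ref{admissible}). Let $\hC$ and $C^\dagger$ be the completion and the weak completion of $C[1/t]$.

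\begin{thrm}[\ref{criterion}]
Let $C$ be admissible. If $H^j(\hC)[1/p]$ is finite dimensional over $\cE$ for $j=i,i+1,i+2$, then
$$H^i(C^\dagger)[1/p]\otimes_{\ed}\cE\longrightarrow H^i(\hC)[1/p]$$
is an isomorphism.
\end{thrm}

We prove this in \S\ref{s1}, and in \S\ref{s2} we attach admissible complexes to diagrams of smooth affinoids. By Gabber's local uniformisation theorem any rigid space has hypercovers by smooth affinoids, after inseparable extension of $F$. Every term of positive dimension in such a hypercover has infinite dimensional cohomology, and the difficulty is to show that the total cohomology is finite dimensional. For this we compare it with derived de Rham--Witt cohomology. That theory is built from coherent sheaves on the singular space itself, so Kiehl's finiteness theorem applies to it (\S\ref{s4}), and it satisfies $h$-descent once $p$ is inverted (\S\ref{s3}). The two halves are put together in \S\ref{s5}.

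Several of the ideas are borrowed. Defining cohomology by smooth hypercovers goes back to Deligne, and in $p$-adic settings to Tsuzuki, Nakkajima and Beilinson. Descent for rational Witt vector cohomology originates in \cite{BBE}, and for Witt differentials it was studied in \cite{ErM}. We deduce it from the theory of truncating invariants \cite{LT,AMMN}, in the spirit of Elmanto and Morrow's treatment of rational syntomic cohomology \cite{ElM}. The finiteness argument in \S\ref{s4} adapts Illusie's for smooth proper schemes \cite[II.2]{Ill}.

We should also say what is not done here. We treat only constant coefficients, and for open spaces $X\setminus Z$ only compact supports. For non-algebraic $X$ we do not compare our groups with $\ell$-adic cohomology or with the theory of \cite{LBV}. In particular we prove nothing new about independence of $\ell$ or the weight-monodromy conjecture.

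\section{Finite dimensionality and base change}\label{s1}

In this section we prove the criterion for overconvergence. We use two facts about modules which are derived complete with respect to an element $g$ of a ring. First, they are stable under kernels, cokernels, images and extensions, and they include all $g$-adically complete modules. Second, by a theorem of Bhatt \cite{Bha}:
\begin{quote}
$(*)$ \ a derived $g$-complete module $M$ with $M[1/g]=0$ is killed by a power of $g$.
\end{quote}
This is a form of the open mapping theorem, and we will use it for both $g=p$ and $g=t$.

\begin{defn}\label{admissible}
A complex $C$ of $S$-modules is \emph{admissible} if:
\begin{enumerate}
\item its terms have no $p$-torsion and no $t$-torsion;
\item for some $c\geq0$, the $t$-power torsion in every term of $C/p$ is killed by $t^c$;
\item the cohomology groups of $C/p$ are derived $t$-complete.
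\end{enumerate}
\end{defn}

By induction on $n$, the torsion in $C/p^n$ is then killed by $t^{cn}$, and the cohomology groups of $C/p^n$ are derived $t$-complete. Let $\hC$ be the termwise $p$-adic completion of $C[1/t]$. For $m\geq0$ and $N\geq c$ put
$$\hC(m,N)=\Big\{\sum_{r\geq0}p^rt^{-m-Nr}x_r\ \Big|\ x_r\in C\Big\}\subset\hC,\qquad C^\dagger=\bigcup_{m,N}\hC(m,N).$$
Thus $C^\dagger$ is a complex of $\cO^\dagger$-modules, whose elements we call overconvergent. We have
\begin{equation}\label{divide}
x\in\hC,\quad px\in\hC(m,N)\quad\Longrightarrow\quad x\in\hC(m+N,N).
\end{equation}
Indeed, in an expansion of $px$ the term $x_0$ is $t$-power torsion modulo $p$. So $t^cx_0\in pC$, and we can divide the expansion by $p$ term by term.

\begin{lem}\label{estimate}
Let $C$ be admissible, with $H^i(\hC)[1/p]$ and $H^{i+1}(\hC)[1/p]$ finite dimensional. Let $e_1,\ldots,e_s\in\hC^i$ be cocycles which give a basis of the former. There is an $a\geq0$, and for each $n$ there is a $b\geq0$, such that every cocycle $z\in\hC^i(m,N)$ satisfies
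\begin{equation}\label{approx}
p^az=dy+\sum_j\lambda_je_j+p^nz'
\end{equation}
for some $y\in t^{-m-2Nn-b}C^{i-1}$, $\lambda_j\in t^{-m-2Nn-b}S$ and some cocycle $z'\in\hC^i$.
\end{lem}

\begin{proof}
Let $H=H^i(\hC)$, and let $L\subset H$ be the free $\cO$-module spanned by the $e_j$. By $(*)$, $H/L$ is killed by a power of $p$, and hence so is the torsion of $H$. The same holds for the torsion of $H^{i+1}(\hC)$. The exact sequence
$$0\to H/p^n\to H^i(\hC/p^n)\to H^{i+1}(\hC)[p^n]\to0$$
now gives an $a$, independent of $n$, such that $p^aH^i(\hC/p^n)$ lies in the image of $L$.

Fix $n$ and put $G=H^i(C/p^n)$, so that $G[1/t]=H^i(\hC/p^n)$. Choose cocycles $g_j$ of $C/p^n$ which map to $t^{b_0}e_j$ in $\hC^i/p^n$, for some $b_0\geq0$. Let $G_0\subset G$ be the $S$-module generated by their classes. Then $p^a(G/G_0)$ is derived $t$-complete and vanishes on inverting $t$. By $(*)$ it is killed by some $t^b$.

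Given $z$, the element $t^{m+Nn}z$ is congruent modulo $p^n$ to some $x\in C^i$. The element $dx$ is $t$-power torsion in $C^{i+1}/p^n$, so $t^{Nn}x$ is a cocycle of $C/p^n$. Hence $p^at^{b+Nn}x$ is, modulo $p^n$, a coboundary plus an $S$-linear combination of the $g_j$. Dividing by $t^{m+2Nn+b}$ gives \eqref{approx}, and $z'$ is a cocycle because $\hC$ has no $p$-torsion.
\end{proof}

\begin{theo}\label{criterion}
Let $C$ be admissible, and suppose that $H^j(\hC)[1/p]$ is finite dimensional over $\cE$ for $j=i,i+1,i+2$. Then $H^i(C^\dagger)[1/p]\otimes_{\ed}\cE\to H^i(\hC)[1/p]$ is an isomorphism.
\end{theo}

\begin{proof}
\emph{Step 1. There is an $a$ such that every overconvergent cocycle $z$ of degree $i+1$ with torsion class in $H^{i+1}(\hC)$ satisfies $p^az\in dC^\dagger$.}

Apply Lemma \ref{estimate} in degree $i+1$. With $H$ and $L$ as in its proof, let $p^{a'}$ kill $H/L$, and take $n=a+a'+1$. Let $z\in\hC(m,N)$. Multiply \eqref{approx} by $p^{a'}$ and pass to cohomology. Since $p^{a'}[z]=0$ and $p^{a'}[z']\in L$, we find that $\lambda_j\in p^{a+1}\cO$. Thus
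$$p^az=dy_0+p^{a+1}z_1,$$
where $y_0=y$ and $z_1$ is again a cocycle with torsion class. By \eqref{divide} we have $z_1\in\hC(m+N',N)$ with $N'=2Nn+b+(a+1)N$. As $N'$ does not depend on $m$, iteration gives elements $y_r\in t^{-m-(r+1)N'}C$ with $p^az=d(\sum_rp^ry_r)$.

\emph{Step 2. The space $H^i(\hC)[1/p]$ has a basis of overconvergent cocycles.}

Let $x\in\hC^i$ be a cocycle and let $l>a$. Write $x=x_0+p^lu$, with $x_0$ in the image of $C^i[1/t]$. Then $p^ldu=-dx_0$, so $du$ is overconvergent by \eqref{divide}. By Step 1, $p^adu=dy$ with $y$ overconvergent. Now $x_0+p^{l-a}y$ is an overconvergent cocycle whose class is congruent to that of $x$ modulo $p^{l-a}H^i(\hC)$. The $\cO$-span of a basis contains a multiple of $H^i(\hC)$ by a power of $p$. So for large $l$ this approximation takes a basis to a basis.

\emph{Step 3. Such a basis $e_1,\ldots,e_s$ spans $H^i(C^\dagger)[1/p]$ over $\ed$.}

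Let $z\in\hC^i(m,N)$ be a cocycle, with $N$ so large that all $e_j\in\hC(N,N)$. Apply Lemma \ref{estimate} in degree $i$, with its constant $a$ and with $n=a+1$. By \eqref{divide}, the cocycle $z'$ lies in $\hC(m+N',N)$ with $N'=3Nn+N+b$. Iterating as before, we obtain
$$p^az=d\Big(\sum_rp^ry_r\Big)+\sum_j\Big(\sum_rp^r\lambda_{j,r}\Big)e_j,$$
with $y_r\in t^{-m-(r+1)N'}C$ and $\lambda_{j,r}\in t^{-m-(r+1)N'}S$. The sums over $r$ are overconvergent, as required.
\end{proof}

\section{Crystalline frames for smooth affinoids}\label{s2}

In this section we attach admissible complexes to smooth affinoids, functorially in finite diagrams. We call an affinoid $Y=\Sp A$ over $F$ \emph{good} if it is smooth and $\Omega^1_{A/F}$ is free.

\begin{defn}
A \emph{crystalline frame} for a good affinoid $\Sp A$ consists of:
\begin{enumerate}
\item the $(p,t)$-adic completion $T$ of a polynomial ring $S[x_1,\ldots,x_r]$;
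\item a surjection of $F$-algebras from the Tate algebra $B=T[1/t]/p$ onto $A$, with kernel $J$;
\item elements $f_1,\ldots,f_e\in T$ whose images generate $J$ and form a basis of $J/J^2$.
\end{enumerate}
A morphism of frames over $\Sp A\to\Sp A'$ is a continuous $S$-algebra map $T'\to T$, compatible with $A'\to A$, which sends variables to variables and each $f'_j$ into the ideal $(p,f_1,\ldots,f_e)$.
\end{defn}

\begin{lem}\label{frames}
Let $(Y_\alpha)$ be a diagram of good affinoids, indexed by a finite category with no cycles of non-identity arrows. Then it lifts to a diagram of crystalline frames.
\end{lem}

\begin{proof}
Choose closed immersions $Y_\beta\to\B_\beta$ into unit polydiscs. Embed $Y_\alpha$ in
$$\B^u\times\prod_{\alpha\to\beta}\B_\beta,$$
where the product runs over all arrows with source $\alpha$, and the map to $\B^u$ is zero. These embeddings are functorial, and the transition maps send variables to variables.

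We claim that condition (3) can be met when $u$ exceeds the ranks of all the $\Omega^1_{Y_\alpha}$. If $\Omega^1_A\cong A^d$, the conormal sequence shows that $J/J^2\oplus A^d$ is free. So the conormal module becomes free after we add $d$ variables which vanish on $Y$. Lift a basis to elements $g_1,\ldots,g_l$ of the ideal $J$. By Nakayama's lemma $J=(g_1,\ldots,g_l,h)$, with $h$ idempotent modulo the $g_j$. Now we use a trick of Mohan Kumar: with one more variable $z$, the ideal $(J,z)$ is generated by $g_1,\ldots,g_l$ and $h+(1-h)z$. These form a basis of its conormal module. Any further variables are added to the list. After multiplication by a power of $t$ the generators lift to $T$.

A transition map sends each $f'_j$ into $(p,f_1,\ldots,f_e)T[1/t]$. We remove the denominator by multiplying the $f'_j$ by a power of $t$. Since there are no cycles, this can be done for one object after another.
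\end{proof}

Given a frame, let $D\subset T[1/p]$ be the $T$-subalgebra spanned by the divided powers $f^{[\nu]}=\prod_jf_j^{\nu_j}/\nu_j!$. It contains the divided powers of all elements of $(p,f_1,\ldots,f_e)$. Hence it is functorial in the frame, and $D[1/t]$ does not depend on the choice of the $f_j$. Let
$$C(Y)=D\otimes_\Z\textstyle\bigwedge^\bullet(dx_1,\ldots,dx_r)$$
be its de Rham complex relative to $S$.

Let $\varphi$ be the $\sigma$-linear endomorphism of $T$ with $\varphi(x_i)=x_i^p$. It preserves $D$, because $\varphi(f_j)\in f_j^p+pT\subset pD$. So does the derivation $\vartheta=t\,\partial/\partial t$. Both act functorially on the complexes $C(Y)$, $C(Y)^\dagger$ and $\hC(Y)$, and $\vartheta\varphi=p\varphi\vartheta$. The $x_i$ form a $p$-basis of $B$ over $F$, so $\hC(Y)$ is the usual complex computing the crystalline cohomology of the ring $A$ over $\cO$. The operators $\varphi$ and $\vartheta$ give its Frobenius and its Gauss--Manin connection.

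\begin{prop}\label{pd}
The complex $C(Y)$ is admissible, and the projection $C(Y)[1/t]/p\to\Omega^\bullet_{A/F}$ is a quasi-isomorphism.
\end{prop}

\begin{proof}
Condition (1) of Definition \ref{admissible} is clear. Put $R=B/(f_1^p,\ldots,f_e^p)$, and let $\Gamma$ be the divided power algebra over $\Z$ on $y_1,\ldots,y_e$. Then $\Gamma/p$ is free over $\F_p[y]/(y_1^p,\ldots,y_e^p)$ on the $y^{[p\nu]}$, and the Koszul complex of $f_1^p,\ldots,f_e^p$ resolves $R$. So the derived tensor product $T[1/t]\otimes_{\Z[y]}\Gamma$, taken along $y_j\mapsto f_j$, is discrete modulo $p$. The ordinary tensor product therefore has no $p$-torsion and equals $D[1/t]$. This gives
\begin{equation}\label{modp}
D[1/t]/p=\bigoplus_\nu R\,f^{[p\nu]}.
\end{equation}

Let $t^c$ kill the $t$-power torsion of the Noetherian ring $T/(p,f_1^p,\ldots,f_e^p)$. Any $x\in D$ can be written as $\sum a_\nu f^{[p\nu]}$ with $a_\nu\in T$. If $x$ vanishes in \eqref{modp}, then every $t^ca_\nu$ lies in $(p,f_1^p,\ldots,f_e^p)\subset pD$. This proves condition (2).

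As $A$ is smooth, the nilpotent thickening $R\to A$ has a section, which identifies $R$ with $A[y]/(y_1^p,\ldots,y_e^p)$. Also $\Omega^1_{R/F}$ is free on the $dx_i$. Hence \eqref{modp} gives an isomorphism of complexes
$$C(Y)[1/t]/p=\bigoplus_\nu\Omega^\bullet_{R/F}\,y^{[p\nu]}=\Omega^\bullet_{A/F}\otimes_{\F_p}K,$$
where $K$ is the divided power de Rham complex of $\Gamma/p$. Since $K$ is homotopy equivalent to $\F_p$, the second assertion follows.

It remains to prove condition (3). Let $\Lambda\subset\Omega^\bullet_{R/F}$ and $\Lambda_A\subset\Omega^\bullet_{A/F}$ be the images of the de Rham complex of $T$. They are open bounded lattices in these Banach spaces, and are $t$-adically complete. The image $\overline{C}$ of $C(Y)$ in $C(Y)[1/t]/p$ is $\bigoplus_\nu\Lambda\,y^{[p\nu]}$. The subcomplex $\Lambda_A\otimes K$ is $\bigoplus_\nu\Lambda'\,y^{[p\nu]}$ for another open bounded lattice $\Lambda'\subset\Omega^\bullet_{R/F}$. Neither lattice depends on $\nu$, so a single power of $t$ carries each of these two complexes into the other. The kernel of $C(Y)/p\to\overline{C}$ is killed by $t^c$. Thus $C(Y)/p$ differs from $\Lambda_A\otimes K\simeq\Lambda_A$ by complexes killed by a power of $t$, and its cohomology is derived $t$-complete.
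\end{proof}

\section{Descent for derived de Rham--Witt cohomology}\label{s3}

In this section we work with schemes. Put $F_n=k\lser{t^{1/p^n}}$, $\F=\bigcup_nF_n$ and $\W=W(\F)$. We write $\sF$ and $\sV$ for the Frobenius and Verschiebung of the de Rham--Witt complex, and $\varphi$ for the map induced by the absolute Frobenius, which is $p^j\sF$ in degree $j$. For a regular Noetherian $\F$-algebra $A$ we use the following facts, due to Illusie \cite{Ill} in the smooth case; see \cite[\S\S2, 9]{BLM} in general.
\begin{itemize}
\item The terms of $W\Omega^\bullet_A$ are $p$-adically complete and have no $p$-torsion.
\item We have $W_n\Omega^\bullet_A=W\Omega^\bullet_A/\Fil^n$, where $\Fil^n=\mathrm{im}\,\sV^n+\mathrm{im}\,d\sV^n$, and the complex $\Fil^n/p^nW\Omega_A^\bullet$ is acyclic.
\item If $dx$ is divisible by $p^n$, then $x\in\mathrm{im}\,\sF^n$.
\end{itemize}

Consider functors $G$ from smooth $\F$-algebras to the derived $\infty$-category of $\W$-modules. Call $G$ \emph{elementary} if it is obtained from Frobenius twists of the functors $\Omega^j$ by finitely many shifts and cones. The Cartier isomorphism shows, by induction on $j$, that the functors of closed and of exact $j$-forms are elementary. By \cite[I.3.9]{Ill} so is $W_n\Omega^j$. Let $\bL G$ denote the left Kan extension of $G$ from polynomial algebras. For elementary $G$ it is a Zariski sheaf, so it is defined on schemes. It agrees with $G$ on smooth algebras, and it commutes with filtered colimits. For a quasi-compact, quasi-separated $\F$-scheme $X$ put
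$$\cW^j(X)=\big(\Rlim_n\,\bL W_n\Omega^j(X)\big)[1/p],\qquad\cW^{\leq i}(X)=\big(\Rlim_n\,\bL W_n\Omega^{\leq i}(X)\big)[1/p],$$
where $\leq i$ denotes the stupid truncation. If $A$ is regular, Popescu's theorem gives $\cW^j(A)=W\Omega^j_A[1/p]$.

\begin{prop}\label{hdescent}
On schemes of finite type over a Noetherian $\F$-algebra, $\cW^j$ is a sheaf for the $h$-topology. If $A'$ is a finite free $A$-algebra of positive rank, then $\cW^j(A)\to\cW^j(A')$ is injective on cohomology.
\end{prop}

\begin{proof}
Let $\TR=\Rlim_n\TR^n$ be topological restriction homology, and put $\cT=\TR[1/p]$. We need three results.
\begin{enumerate}
\item[(a)] A map of connective ring spectra which are $\F_p$-modules induces an equivalence on $\cT$ if it is an isomorphism on $\pi_0$. Indeed, by \cite[Theorem C]{AMMN} it induces a quasi-isogeny of cyclotomic spectra on $\mathrm{THH}$, and the cyclotomic homotopy groups are the homotopy groups of $\TR$ \cite{AN}.
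\item[(b)] A localising invariant $E$ such that $E(R)\simeq E(\pi_0R)$ for all connective ring spectra $R$ takes Nisnevich squares and abstract blow-up squares to cartesian squares \cite[Theorem E]{LT}.
\item[(c)] For $A$ smooth over $\F$ we have $\pi_*\TR^n(A)=W_n\Omega^*_A[\beta_n]$, with $\beta_n$ of degree $2$, and restriction sends $\beta_n$ to a multiple of $p\beta_{n-1}$ \cite{Hes}.
\end{enumerate}
By (a), the invariant $E(R)=\cT(R\otimes_{\mathbb{S}}\F_p)$ satisfies the hypothesis of (b), and it agrees with $\cT$ on $\F_p$-schemes. So $\cT$ takes both kinds of square to cartesian squares.

The functor $\TR^n$ is a finite extension of homotopy orbits of $\mathrm{THH}$, so it is left Kan extended from polynomial algebras. Kan extend its Postnikov filtration and pass to the limit over $n$. This gives a filtration of $\TR$ whose $j$th step is $(j-1)$-connective on affine schemes. By (c), restriction from level $2n$ to level $n$ is zero on the cokernel of $W_\bullet\Omega^j\to\pi_j\TR^\bullet$. So after inverting $p$ the graded pieces are the $\cW^j[j]$. For a given scheme, only finitely many of them contribute to each homotopy group.

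The natural endomorphism $\sV\varphi$ of $\TR$ respects the filtration, and acts on the $j$th graded piece as $\sV p^j\sF=p^{j+1}$. These scalars are distinct. Hence the spectral sequence of the filtration degenerates, and there is a natural decomposition into eigenspaces
\begin{equation}\label{split}
\pi_m\cT(X)=\bigoplus_jH^{j-m}\cW^j(X).
\end{equation}
The same argument applies to the total fibre of $\cT$ on any square of schemes. Therefore each $\cW^j$ takes Nisnevich squares and abstract blow-up squares to cartesian squares.

Let $A'$ be free of rank $r>0$ over $A$. Restriction of scalars along $A'^{\otimes l}\to A'\otimes_AA'^{\otimes l}$ defines transfer maps on $\cT$. They commute with base change, and pullback followed by transfer is multiplication by $r$. So they give a homotopy between $r$ and $0$ on the augmented \v{C}ech complex of $\pi_m\cT$. This complex is thus exact, and by \eqref{split} so is that of each $H^a\cW^j$. This proves the injectivity, and also descent along $A\to A'$ \cite[1.2.4.12]{HA}.

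Over a henselian local ring every fppf cover is refined by a finite free one. So Nisnevich covers and finite free covers generate the fppf topology, and $\cW^j$ is an fppf sheaf. An fppf sheaf which takes abstract blow-up squares to cartesian squares is an $h$-sheaf \cite[Theorem 2.9]{BS}.
\end{proof}

For an affinoid algebra $A$ over $F_n$ put $A_\infty=A\otimes_{F_n}\F$. This ring is Noetherian, since it has a faithfully flat map to the affinoid algebra $A\,\widehat{\otimes}\,\widehat{\F}$. Its Frobenius is finite, so it is excellent by Kunz's theorem.

Let $X$ be of finite type over $A_\infty$. We use Gabber's local uniformisation theorem \cite[VII.1.1]{ILO} in the following form, which results from the normal form for alteration covers \cite[II.3.2.1]{ILO} and Raynaud--Gruson flattening.
\begin{quote}
(G) \ There are maps $V\to X'\to X$, where $X'$ is a disjoint union of modifications of the reduced irreducible components of $X$, and $V\to X'$ is finite, flat and surjective. There is a Zariski cover $(V_\alpha)$ of $V$ such that each $V_\alpha\to X$ factors through a regular affine $X$-scheme $Y_\alpha$ of finite type, with $\dim Y_\alpha\leq\dim X$.
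\end{quote}

\begin{prop}\label{bounds}
If $X$ is of finite type over $A_\infty$, then $\cW^j(X)$ is concentrated in degrees $\geq0$, and it vanishes for $j>\dim X$.
\end{prop}

\begin{proof}
Let $P=H^a\cW^j$ with $a<0$. We claim that every $s\in P(X)$ vanishes locally for the cdh topology. By induction on the dimension it suffices to prove this on $X'$. Since $P(Y_\alpha)=0$, the class $s$ vanishes on each $V_\alpha$. Over a henselian local ring of $X'$ the scheme $V$ is a disjoint union of local schemes, each of which maps to some $V_\alpha$. So Nisnevich locally on $X'$ the pullback of $s$ to $V$ is zero, and the claim follows from the injectivity in Proposition \ref{hdescent}. On finite dimensional Noetherian schemes, a presheaf of complexes which takes Nisnevich and abstract blow-up squares to cartesian squares agrees with its cdh hypercohomology \cite{Voe}. This proves the first assertion.

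For the second, let $j>d$, and assume the result in dimensions less than $d$. Let $Y$ be regular and affine of dimension at most $d$. Its closed points have residue fields finite over $\F$, so $\Omega^1_Y$ is locally generated by $d$ elements. Hence $\Omega^j_Y=0$, and $\cW^j(Y)=0$ by \cite[I.3.9]{Ill}.

Suppose that $\cW^j$ is non-zero on some scheme of dimension at most $d$. Let $a\geq0$ be the least degree in which this happens, and put $P=H^a\cW^j$. On such schemes $P$ is injective along Zariski covers, by minimality of $a$, and hence also along finite flat surjections. Moreover $P(X)=P(X')$, by the blow-up square and the induction hypothesis. So $P(X)\to\prod_\alpha P(V_\alpha)$ is injective. But this map factors through $\prod_\alpha P(Y_\alpha)=0$, a contradiction.
\end{proof}

Thus $\cW^{\leq i}(X)$ does not depend on $i\geq\dim X$, and we denote it by $\cW(X)$. The functor $\cW=\Rlim_i\cW^{\leq i}$ is an $h$-sheaf concentrated in degrees $\geq0$.

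\section{De Rham--Witt cohomology of rigid spaces}\label{s4}

In this section we transfer $\cW$ to rigid spaces and prove that it is finite dimensional on proper ones. Let $\mathrm{Rig}$ be the colimit over $n$ of the categories of quasi-compact separated rigid spaces over $F_n$. For an elementary functor $G$ put $\bL G(\Sp A)=\bL G(A_\infty)$.

\begin{lem}\label{coherent}
The functor $\bL G$ satisfies descent for finite affinoid coverings, and so extends to $\mathrm{Rig}$. If $Y$ is a proper scheme over an affinoid algebra, then $\bL G(Y_\F)\simeq\bL G(Y^\an)$. If $X\in\mathrm{Rig}$ is proper, then the cohomology groups of $\bL G(X)$ have finite length over $\W$.
\end{lem}

\begin{proof}
We may assume that $G=\Omega^j$ and that the ground field is $F$. Then $\bL G(\Sp A)=\bigwedge^j\LL_{A/F}\otimes_F\F$, where $\LL$ is the algebraic cotangent complex. The rings $F[x]$ and $F\langle x\rangle$ have the same $p$-basis $t,x_1,\ldots,x_r$. So the relative Frobenius of the flat map $F[x]\to F\langle x\rangle$ is an isomorphism, and its cotangent complex vanishes. It follows that $\LL_{B/F}$ has finitely generated cohomology modules whenever $B$ is of finite type over an affinoid algebra.

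Let $\Sp A'$ be an affinoid open in $(\Spec B)^\an$. The map $B\to A'$ is flat. Every maximal ideal of $A'$ has the form $\mathfrak{m}A'$ with $B/\mathfrak{m}=A'/\mathfrak{m}A'$. So the derived fibres of $\LL_{A'/B}$ at all maximal ideals vanish, and $\LL_{A'/B}=0$ by Nakayama's lemma. Hence $\bigwedge^j\LL$ defines a bounded above complex with coherent cohomology on any rigid space, compatibly with analytification. The three assertions now follow from Tate's acyclicity theorem, GAGA over an affinoid base \cite{Kop}, and Kiehl's finiteness theorem \cite{Kie}.
\end{proof}

We define $\cW^j$, $\cW^{\leq i}$ and $\cW$ on $\mathrm{Rig}$ by the same formulas as before. They satisfy the first two assertions of the lemma, and the bounds of Proposition \ref{bounds}.

\begin{prop}\label{finite}
If $X\in\mathrm{Rig}$ is proper, then each $H^a\cW(X)$ is finite dimensional over $\W[1/p]$, and $\varphi$ acts bijectively on it. It vanishes for $a>2\dim X$.
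\end{prop}

\begin{proof}
Fix $i\geq\dim X$, and consider the functor $M=W\Omega^{\leq i}$ on smooth algebras. Let $v$ be the injective endomorphism of $M$ which is $p^{i-j}\sV$ in degree $j$. Then $v\varphi=\varphi v=p^{i+1}$, which gives the bijectivity of $\varphi$. The complex $M/vM$ is the quotient of $W\Omega^\bullet$ by the $(i+1)$st step of the Nygaard filtration. The graded pieces of that filtration are quasi-isomorphic to Frobenius twists of canonical truncations of $\Omega^\bullet$ \cite[\S8.2]{BLM}. So $M/vM$ is elementary, and hence so is each $M/v^sM$.

We next compare the towers $(M/v^sM)$ and $(W_n\Omega^{\leq i})$. Let $M_n\subset M$ be the subcomplex with terms $p^nW\Omega^j$ for $j<i$ and $\sV^nW\Omega^i$ in degree $i$. Then $M_{s(i+1)}\subset v^sM\subset M_s$. We claim that $M/M_n\to W_n\Omega^{\leq i}$ is a quasi-isomorphism. Let $Q=\Fil^n/p^nW\Omega^\bullet$, which is acyclic. The kernel of our map is
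$$Q^0\to\cdots\to Q^{i-1}\to Q^i/U,$$
where $U$ is the image of $\sV^nW\Omega^i$. So it suffices to show that $Q^i=U\oplus dQ^{i-1}$. The two submodules clearly span. If $d\sV^nx=\sV^ny$, then applying $\sF^n$ gives $dx=p^ny$. Hence $x=\sF^nx'$, and $d\sV^nx=p^ndx'$ vanishes in $Q^i$. This proves the claim.

It follows that $\cW(X)=N[1/p]$, where $N=\Rlim_s\,\bL(M/v^sM)(X)$. Put $H=H^a(N)$. By Lemma \ref{coherent}, $H$ is an inverse limit of $\W$-modules of finite length on which $v$ is nilpotent. Also $H/vH$ embeds in $H^a\bL(M/vM)(X)$, so it has finite length. Hence $H$ is finitely generated over the Noetherian skew power series ring $\W\pow{v}$.

Let $H'$ be the quotient of $H$ by its $p$-power torsion. Both $p$ and $v$ are injective on $H'$. By the snake lemma, the kernel and cokernel of $v$ on $H'/p$ have the same lengths as those of $p$ on $H'/v$. These two lengths are equal, since $H'/v$ has finite length. So the finitely generated $\F\pow{v}$-module $H'/p$ has rank zero, that is, it is finite dimensional over $\F$. As $H'$ is $p$-adically separated, it is finitely generated over $\W$.

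Finally, $\bL W_n\Omega^j$ is locally concentrated in degrees $\leq0$, and $X$ has cohomological dimension at most $\dim X$ \cite[2.5.8]{dJvdP}. There is no $\lim^1$ term for modules of finite length. So $\cW^j(X)$ lies in degrees $\leq\dim X$, and the vanishing follows.
\end{proof}

\begin{defn}
The \emph{$h$-topology} on $\mathrm{Rig}$ is generated by finite admissible open coverings and by the maps $Y^\an\to\Sp A$, for $Y\to\Spec A$ proper and surjective.
\end{defn}

\begin{prop}\label{cover}
The functor $\cW$ is an $h$-sheaf on $\mathrm{Rig}$. Every object of $\mathrm{Rig}$ has an $h$-cover by a good affinoid.
\end{prop}

\begin{proof}
Descent along $Y^\an\to\Sp A$ follows from Proposition \ref{hdescent}, on applying Lemma \ref{coherent} to each term of the \v{C}ech nerve. Any base change of such a map is locally of the same form, so $\cW$ is a sheaf.

For the second assertion we may assume that the object is $\Sp A$. Apply (G) to $\Spec A_\infty$ and descend all the data to some $F_n$. The $Y_\alpha$ are then geometrically regular over $F_n$, so the $Y_\alpha^\an$ are smooth. The quasi-compact space $V^\an$ has a finite affinoid covering, each member of which maps to a good affinoid open of some $Y_\alpha^\an$. These finitely many good affinoids form an $h$-cover of $\Sp A$, since this family is refined by one. Multiply them by polydiscs so that they have the same dimension, and take the disjoint union.
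\end{proof}

\section{Independence of the hypercover and the monodromy theorem}\label{s5}

In this section we prove the main theorem. Let $S_n,\cO_n,\cE_n,\ed_n$ be the rings obtained by replacing $t$ with $t^{1/p^n}$. We embed them in $\W[1/p]$ by sending $t^{1/p^n}$ to its Teichm\"uller lift. This is compatible with $\sigma$. The results of \S\S\ref{s1}--\ref{s2} apply over $F_n$. We keep the normalisation $\vartheta=t\,\partial/\partial t$ for all $n$, so that $\vartheta$ acts after inverting $p$.

For a proper pair $(X,Z)$, let $\HH^i(X,Z)$ be the cohomology of the fibre of $\cW(X)\to\cW(Z)$. By Proposition \ref{finite} it is finite dimensional over $\W[1/p]$, with bijective Frobenius. If $E\subset\W[1/p]$ is a subfield, an \emph{$E$-structure} on $\HH^i(X,Z)$ means the $E$-span of a basis.

For a semi-simplicial object $Y_\bullet$ over $X$, write $M_r(Y)$ for its $r$th matching object, that is, the $r$th term of its $(r-1)$-coskeleton over $X$. Thus $M_0(Y)=X$.

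\begin{defn}
An \emph{$m$-presentation} of $(X,Z)$ over $F_n$ is a morphism $Z_\bullet\to Y_\bullet$ of $m$-truncated semi-simplicial good affinoids over $F_n$, lying over $Z\to X$, together with a lift to a diagram of crystalline frames. We require that for $r\leq m$ the maps
$$Y_r\to M_r(Y),\qquad Z_r\to M_r(Z)\times_{M_r(Y)}Y_r$$
be $h$-covers. The \emph{complex} $C$ of the presentation is the total complex of $C(Y_\bullet)\to C(Z_\bullet)$.
\end{defn}

For each $m$, presentations exist over some $F_n$, by Proposition \ref{cover}, induction on $r$ and Lemma \ref{frames}. The complex $C$ is admissible by Proposition \ref{pd}, and $\hC$ computes the crystalline cohomology of $(Y_\bullet,Z_\bullet)$ over $\cO_n$.

\begin{prop}\label{structure}
Let $C$ be the complex of an $m$-presentation over $F_n$. For $i<m$ there is a natural $\varphi$-equivariant map which identifies $H^i(\hC)[1/p]$ with an $\cE_n$-structure on $\HH^i(X,Z)$. For $i<m-2$ it identifies $H^i(C^\dagger)[1/p]$ with an $\ed_n$-structure.
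\end{prop}

\begin{proof}
First consider a single framed affinoid $Y=\Sp A$. We recall the comparison map of \cite[II.1]{Ill}. The Frobenius lift on $T$ gives a homomorphism $\theta:T\to W(A_\infty)$, with $\theta(t)=[t]$ and $\theta(x_i)=[x_i]$. It sends the $f_j$ into the divided power ideal $\sV W(A_\infty)$, so it extends to $D[1/t]$. Modulo any power of $p$, a derivation of $T$ is determined by its values on $t^{1/p^n}$ and the $x_i$. Since $d[t^{1/p^n}]=0$, the map $\theta$ extends to a map of complexes, and hence to
$$\hC(Y)\,\widehat{\otimes}_{\cO_n}\W\longrightarrow W\Omega^\bullet_{A_\infty},$$
where the tensor product is $p$-adically completed. This map is $\varphi$-equivariant and functorial in the frame. Modulo $p$ both sides map quasi-isomorphically to $\Omega^\bullet_{A/F_n}\otimes\F$, the left by Proposition \ref{pd} and the right because $A_\infty$ is regular. So it is a quasi-isomorphism. After inverting $p$ its target is $\cW(Y)$.

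Extend the truncated hypercovers to full semi-simplicial hypercovers in $\mathrm{Rig}$. The sheaf $\cW$ is concentrated in degrees $\geq0$, so it satisfies descent for these \cite[\S A.5]{SAG}, and the terms of level greater than $m$ do not affect cohomology in degrees less than $m$. Hence
$$H^i(\hC\,\widehat{\otimes}\,\W)[1/p]=\HH^i(X,Z)\qquad(i<m).$$

Now $\W$ is the completed free $\cO_n$-module on the $[t]^q$, for $q\in\Z[1/p]$ with $0\leq q<p^{-n}$. Comparing coefficients of $[t]^q$ shows that classes in $H^i(\hC)[1/p]$ which are independent over $\cE_n$ remain independent over $\W[1/p]$. So $H^i(\hC)[1/p]$ is finite dimensional. Let $e_j$ be cocycles giving a basis. By $(*)$ there is an $a$ such that $p^a$ times any cocycle lies in $d\hC+\sum_j\cO_ne_j$. A cocycle of $\hC\,\widehat{\otimes}\,\W$ is a sum $\sum_qz_q[t]^q$, where the $z_q$ are cocycles tending to zero. We can therefore write $p^az_q=dy_q+\sum_j\lambda_{j,q}e_j$, with $y_q$ and $\lambda_{j,q}$ tending to zero. Summing over $q$ shows that the $e_j$ span $\HH^i(X,Z)$. This proves the first assertion, and the second follows from Theorem \ref{criterion}.
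\end{proof}

\begin{prop}\label{independent}
For $m>i+2$, the $\ed_n$-structure on $\HH^i(X,Z)$ and its operator $\vartheta$ are independent of the presentation, up to increasing $n$. They are functorial in $(X,Z)$.
\end{prop}

\begin{proof}
Increasing $n$ replaces $C$ by $C\otimes_{S_n}S_{n+1}$, so it extends scalars in the cohomology and pulls back the connection. Truncating a presentation at a level greater than $i+2$ does not change $H^i$. Multiplying all the $f_j$ in a presentation by the same power of $t$ leaves $\hC$ unchanged and can only shrink $C^\dagger$. So it does not change the $\ed_n$-structure either, since one such structure cannot properly contain another.

Let $(X',Z')\to(X,Z)$ be a morphism, and take $m$-presentations of both pairs, with complexes $C'$ and $C$. We construct a third presentation $Z''_\bullet\to Y''_\bullet$, of $(X',Z')$, which maps to both. Inductively, let $Y''_r$ be a good affinoid which covers the fibre product of the pullbacks to $M_r(Y'')$ of $Y_r\to M_r(Y)$ and $Y'_r\to M_r(Y')$. Choose $Z''_r$ over $M_r(Z'')\times_{M_r(Y'')}Y''_r$ in the same way. Construct frames as in Lemma \ref{frames}, including among the variables those of the two given frames. After multiplying the $f_j$ in the given presentations by a power of $t$, we obtain maps
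$$C\longrightarrow C''\longleftarrow C'.$$
They commute with $\varphi$, with $\vartheta$, and with the maps to $\HH^i$. The second induces an inclusion of $\ed_n$-structures on $\HH^i(X',Z')$, hence an equality. This proves functoriality, and the case of the identity morphism gives independence.
\end{proof}

It remains to descend from $\ed_n$ to $\ed$. Let $H_n\subset\HH^i(X,Z)$ be the $\ed_n$-structure just constructed, for $n$ large. It is stable under $\varphi$, and $\varphi$ takes a basis to a basis. Since $k$ is perfect, $\sigma^n$ is an isomorphism from $\ed_n$ to $\ed$. We define
$$H^i_\rig(X,Z/\ed)=\varphi^n(H_n)\subset H_n.$$
This is an $\ed$-structure on $\HH^i(X,Z)$. It is stable under $\varphi$, and also under $\vartheta$ because $\vartheta\varphi=p\varphi\vartheta$. It does not depend on $n$, because $\varphi(\ed_{n+1}H_n)=\ed_n\varphi(H_n)=H_n$.

\begin{theo}\label{main}
The groups $H^i_\rig(X,Z/\ed)$ are finite dimensional $(\varphi,\nabla)$-modules over $\ed$, contravariantly functorial in the proper pair $(X,Z)$.
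\begin{enumerate}
\item For every $m$-presentation over $F_n$ with $m>i+2$ there is an isomorphism of $(\varphi,\nabla)$-modules
$$H^i_\rig(X,Z/\ed)\otimes_{\ed}\cE_n\cong H^i_{\mathrm{crys}}(Y_\bullet,Z_\bullet/\cO_n)[1/p].$$
\item There is a long exact sequence
$$\cdots\to H^i_\rig(X,Z/\ed)\to H^i_\rig(X/\ed)\to H^i_\rig(Z/\ed)\to\cdots,$$
and $H^i_\rig(X/\ed)=0$ for $i>2\dim X$.
\item If $g:X'\to X$ is projective and is an isomorphism over $X\setminus Z$, then it induces isomorphisms $H^i_\rig(X,Z/\ed)\cong H^i_\rig(X',g^{-1}Z/\ed)$.
\end{enumerate}
\end{theo}

\begin{proof}
The first sentence and (1) follow from Propositions \ref{structure} and \ref{independent}. The sequence in (2) is that of the total complex of $C(Y_\bullet)^\dagger\to C(Z_\bullet)^\dagger$, and the vanishing is part of Proposition \ref{finite}. It suffices to check (3) on $\HH^i$, that is, to show that $\cW$ takes the square formed by the two pairs to a cartesian square. This is local on $X$. Over an affinoid the square is the analytification of an abstract blow-up square, so the claim follows from Lemma \ref{coherent} and Proposition \ref{hdescent}.
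\end{proof}

If $X$ is smooth and connected we may take the $Y_r$ to be disjoint unions of affinoid opens of $X$, with $n=0$. Then (1) says that the crystalline cohomology of $X$ itself is overconvergent. We now check that the theory extends the algebraic one.

\begin{prop}\label{algebraic}
Let $X$ be a proper $F$-scheme and $Z$ a closed subscheme. There is an isomorphism of $(\varphi,\nabla)$-modules
$$H^i_\rig(X^\an,Z^\an/\ed)\otimes_{\ed}\cE\cong H^i_{c,\rig}((X\setminus Z)/\cE).$$
In particular $H^i_\rig(X^\an/\ed)$ is isomorphic to the group $H^i_\rig(X/\ed)$ of Lazda and P\'al.
\end{prop}

\begin{proof}
Fix $m>i+2$. By de Jong's theorem \cite{dJ}, over some $F_n$ there is a morphism $Z^\sharp_\bullet\to X^\sharp_\bullet$ of $m$-truncated proper hypercovers of $Z\to X$ with smooth proper terms. The usual inductive construction makes the maps $Z^\sharp_r\to M_r(Z^\sharp)\times_{M_r(X^\sharp)}X^\sharp_r$ surjective. Rigid cohomology satisfies proper descent \cite{Tsu} and agrees with crystalline cohomology on smooth proper schemes \cite{Ber}. So $H^i_{c,\rig}((X\setminus Z)/\cE)\otimes\cE_n$ is the rational crystalline cohomology of $(X^\sharp_\bullet,Z^\sharp_\bullet)$.

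As in the proof of Proposition \ref{independent}, after increasing $n$ there is a presentation of $(X^\an,Z^\an)$ which maps to the analytification of this diagram. Pullback in crystalline cohomology gives a morphism of $(\varphi,\nabla)$-modules
$$H^i_{c,\rig}((X\setminus Z)/\cE)\otimes\cE_n\longrightarrow H^i_\rig(X^\an,Z^\an/\ed)\otimes\cE_n.$$
Extend scalars to $\W[1/p]$. By Illusie's comparison theorem and Propositions \ref{hdescent} and \ref{bounds}, we obtain the map induced by $\cW(X_\F)\to\cW(X^\an)$ and $\cW(Z_\F)\to\cW(Z^\an)$. This is an isomorphism by Lemma \ref{coherent}. Taking images under $\varphi^n$ descends the isomorphism to $\cE$. The last assertion follows from the base change theorem of \cite{LP2}, since extension of scalars from $\ed$ to $\cE$ is fully faithful on $(\varphi,\nabla)$-modules \cite{Ked3}.
\end{proof}

Every $(\varphi,\nabla)$-module over $\cR$ is quasi-unipotent \cite{And,Ked2,Meb}. Theorem \ref{main} therefore gives the $p$-adic monodromy theorem for rigid spaces.

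\begin{cor}\label{monodromy}
For every proper pair $(X,Z)$ over $k\lser{t}$, the module $H^i_\rig(X,Z/\ed)\otimes_{\ed}\cR$ becomes unipotent over the Robba ring of a finite separable extension of $k\lser{t}$. If $k$ is finite, it therefore has an associated Weil--Deligne representation, by Marmora's construction \cite{Mar}.\qed
\end{cor}

\end{document}
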